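\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\bK}{\mathbf K}
\newcommand{\bA}{\mathbf A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\tU}{\widetilde U}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}

\newtheorem{lm}{Lemma}[section]
\newtheorem{prob}{Problem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\begin{document}

\title[Bounded generation by conjugacy classes]{Bounded generation by conjugacy classes\\ in anisotropic arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the spin group of a quadratic form in at least $7$ variables, or the special unitary group of a hermitian form in at least $5$ variables, over a number field. The form may be anisotropic. We prove that if $G$ has rank at least $2$ at some place of $S$, then every conjugacy class of an $S$-arithmetic subgroup of $G$ has finite width.

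This yields cocompact lattices in $\SO(p,q)$, $\SU(p,q)$ and $\SL(n,\mathbb R)$ in which the commutator, and every other word, has finite width, and on which all bi-invariant metrics are bounded. Earlier results of this kind for anisotropic groups assumed the Generalised Riemann Hypothesis.
\end{abstract}

\maketitle

\section*{Introduction}

For an element $\gamma$ of a group $\Gamma$, let $B_k(\gamma,\Gamma)$ be the set of products of at most $k$ conjugates of $\gamma^{\pm1}$. The conjugacy class of $\gamma$ has {\bf finite width} if some $B_k(\gamma,\Gamma)$ is the whole normal closure of $\gamma$. Similarly, a group word has finite width if its values and their inverses generate the verbal subgroup in a bounded number of steps. We study these properties for arithmetic groups of higher rank.

For Chevalley groups over number rings they follow from bounded elementary generation, which goes back to David Carter, Gordon Keller and Oleg Tavgen \cite{CaKe,Tav}. We refer to \cite{KLPV} for its uniform version and its extension to Steinberg groups. As is pointed out there, a theorem of Alexei Stepanov \cite{Ste} makes bounded elementary generation {\it equivalent\/} to finite commutator width.

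Only the second of these properties makes sense for an anisotropic group, which has no unipotent elements. Whether cocompact lattices of higher rank have finite commutator width, or are bounded in the sense of \cite{BIP}, is a well-known question, see \cite{GaKe,AM22}. The main results on it were the following.

\smallskip
$\bullet$ Marc Burger and Nicolas Monod \cite{BuMo} proved that these lattices have no unbounded quasimorphisms. Thus the {\it stable\/} commutator length vanishes.

\smallskip
$\bullet$ Pietro Corvaja, Andrei Rapinchuk, Jinbo Ren and Umberto Zannier \cite{CRRZ} proved that an infinite $S$-arithmetic subgroup of an anisotropic simple group is never a finite product of cyclic subgroups. So the classical route to finite width is closed.

\smallskip
$\bullet$ Nir Avni and Chen Meiri \cite{AM22} proved finite width of conjugacy classes for many anisotropic orthogonal groups, for instance in large dimension when $S$ contains a finite place, {\it assuming the Generalised Riemann Hypothesis}. Their method gives unconditional results for certain isotropic groups \cite{AM25}.

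\smallskip
To our knowledge, no case has been settled unconditionally for anisotropic groups. Let $K$ be a number field and $S$ a finite set of its places containing the archimedean ones.

\begin{maintheorem}\label{A}
Let $G=\Spin(V)$ for a quadratic space $V$ of dimension $\ge7$ over $K$, or $G=\SU(V)$ for a hermitian space $V$ of dimension $\ge5$ over a quadratic extension of $K$. Assume that $G$ has rank $\ge2$ at some place $v_0\in S$. Let $\Gamma\le G(K)$ be an $S$-arithmetic subgroup. Then
\begin{enumerate}
\item[{\rm1)}] every conjugacy class of $\Gamma$ has finite width;
\item[{\rm2)}] every word has finite width in $\Gamma$; in particular, $\Gamma$ has finite commutator width;
\item[{\rm3)}] every bi-invariant metric on $\Gamma$ is bounded.
\end{enumerate}
\end{maintheorem}

We derive this from a statement that is uniform both in the element and in the level. Call a real place $v$ {\it compact\/} if $G(K_v)$ is compact, and fix a bi-invariant Riemannian metric on each such $G(K_v)$. The integer $w$ below depends on $K$ alone and is defined in \S\,\ref{rec}.

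\begin{maintheorem}\label{B}
Let $G$ and $S$ be as in Theorem~\ref{A}. For every $\varepsilon>0$ there is $k$ with the following property. Let $\Delta$ be an $S$-congruence subgroup, and let $\gamma\in\Delta$ be a non-central element whose distance from the centre is at least $\varepsilon$ at all compact places. Then $B_k(\gamma,\Delta)$ contains a subgroup of index at most $2w$ in some $S$-congruence subgroup.
\end{maintheorem}

The dependence on $\varepsilon$ cannot be avoided, since arithmetic subgroups are dense at the compact places. In terms of lattices, Theorem~\ref{A} has the following consequence.

\begin{maintheorem}\label{C}
Let $p,q\ge2$. The conclusions of Theorem~\ref{A} hold for every lattice in $\SO(p,q)$ if $p+q\ge7$ is odd. They hold for some cocompact lattices in each of the groups $\SO(p,q)$, $p+q\ge7$; $\SU(p,q)$, $p+q\ge5$; and $\SL(n,\mathbb R)$, $\SL(n,\mathbb C)$, $\SL(n,\mathbb Q_\ell)$, $n\ge5$.
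\end{maintheorem}

The strategy is that of Avni and Meiri. One passes to an ultrapower, where finite width becomes a congruence subgroup problem, and shows that the corresponding kernel is first central and then finite. For Chevalley groups this use of compactness goes back to Carter, Keller and Paige, see \cite{Mor}. The ingredients, and their origins, are as follows.

\smallskip
$\bullet$ Centrality comes from Martin Kneser's study of orbits on spheres \cite{Kne}. Bounded versions of it for orthogonal groups appear in \cite{AM23,AM22}. We give a proof that covers unitary groups too.

\smallskip
$\bullet$ The kernel is then controlled by Steinberg symbols on the ultrapower of the adele ring. Here we use the work of Michael Stein \cite{St71,St73} and Vinay Deodhar \cite{Deo}.

\smallskip
$\bullet$ Relations between the symbols come from anisotropic tori, as in the computation of the metaplectic kernel by Gopal Prasad and Rapinchuk \cite{PrRa}.

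\smallskip
$\bullet$ The main new step is Lemma~\ref{exponent}. In an ultrapower, the identity $\{a,b^d\}=\{a^d,b\}$ is not available for infinite exponents $d$, so the classical uniqueness proofs for reciprocity laws do not apply. We move a symbol through two auxiliary primes and then kill it by a unit of the torus. The use of high powers of auxiliary primes is modelled on the treatment of $\SL_2$ by Maxim Vsemirnov \cite{Vse} and by Aleksander Morgan, Rapinchuk and Sury \cite{MRS}. The only analytic input is the Chebotarev theorem.

\smallskip
After the preliminaries in \S\,\ref{prelim}, we treat orbits on spheres in \S\,\ref{spheres} and centrality in \S\,\ref{central}. The symbols are introduced in \S\,\ref{k2}, and in \S\,\ref{rec} we show that they generate a finite group. The main theorems are deduced in \S\,\ref{proofs}, and \S\,\ref{final} lists the cases that remain open.

\section{Notation and preliminaries}\label{prelim}

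For the standard facts on algebraic groups over number fields see \cite{PlRa}.

\subsection{The groups}
Let $F$ be either $K$ or a quadratic extension of $K$. Let $V$ be a non-degenerate hermitian space of dimension $n$ over $F$, with form $(x,y)$. Then $q(x)=(x,x)$ is a quadratic form over $K$. A subspace is {\it isotropic at $v$} if $q$ has a non-trivial zero on it over $K_v$. We put $G=\Spin(V)$ if $F=K$, and $G=\SU(V)$ otherwise. In this section it is enough that $n\ge5$, respectively $n\ge4$. We always assume that $G$ has rank $\ge2$ at $v_0\in S$. Stabilisers of vectors are indicated by subscripts.

Put $S'=S\setminus\{v_0\}$. Let $\mathbb A$ and $\mathbb A'$ be the rings of adeles outside $S$ and outside $v_0$, respectively. For a compact open subgroup $U\le G(\mathbb A)$ put
$$
\Gamma_U=G(K)\cap U,\qquad \tU=U\times\prod_{v\in S'}G(K_v)\le G(\mathbb A').
$$
The groups $\Gamma_U$ are the {\it congruence subgroups}. By strong approximation, $\Gamma_U$ is dense in $\tU$.

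\begin{lm}\label{local}
For every $\varepsilon>0$ there is $k$ with the following property. Let $\gamma\in\Gamma_U$ be non-central and at distance $\ge\varepsilon$ from the centre at all compact places. Then the products of $k$ elements of the form $g\gamma g^{-1}h\gamma^{-1}h^{-1}$, $g,h\in\tU$, cover $\tU_1$ for some open subgroup $U_1\le U$.
\end{lm}

\begin{proof}
We may assume that $U=\prod U_v$ and argue at each place separately. The Lie algebra $\mathfrak g$ is simple and $\Gamma_U$ is Zariski dense. Hence there are $g_1,\dots,g_m\in\Gamma_U$, $m=\dim G$, with $\sum\mathrm{Ad}(g_i)(1-\mathrm{Ad}\,\gamma)\mathfrak g=\mathfrak g$. The product map for $m$ factors is then a submersion at the point $(g_i,g_i)_i$, where its value is $1$. So $m$ factors give a neighbourhood of $1$ at every place. By Hensel's lemma they give the first congruence subgroup at almost all places. At a compact place the neighbourhood can be taken to depend only on $\varepsilon$, by compactness, and a bounded power of it is the whole group.

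It remains to cover the groups of points over the residue fields at almost all places, and the groups $G(K_v)$ for non-compact $v\in S'$. Over an infinite field, isotropic groups of our types are perfect and simple modulo the centre \cite{Tit}. Applied to ultraproducts of the fields in question, this gives a bound valid for all non-central elements.
\end{proof}

\subsection{Ultrapowers}
Fix a non-principal ultrafilter on $\mathbb N$, and let $\bK$ and $\bA$ be the ultrapowers of $K$ and $\mathbb A$. An object is {\it internal\/} if it is the ultraproduct of a sequence of ordinary objects, and {\it standard\/} if that sequence is constant. Ultraproducts of finite sets are called {\it hyperfinite}. The theorems of number theory hold for internal objects, by \L o\'s's theorem. We also use {\it saturation\/}: an internal set covered by countably many internal sets is covered by finitely many of them.

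From now until the end of the proof of Theorem~\ref{D}, the data $K,S,V$ are standard. Vectors, places, quadratic extensions, exponents and open sets are internal, and we write $\Gamma_U=G(\bK)\cap U$. In contrast, the subgroups $N$ below, their quotients, and homomorphisms to these quotients are {\it arbitrary}. Generation, normal closures and commutator subgroups are understood in the abstract sense.

A subgroup $N$ is {\bf large in $\Gamma_U$} if it is normal in $\Gamma_U$ and meets every non-empty open subset of $\tU$. In this case, for every open subgroup $U_1\le U$, the group $N\cap\Gamma_{U_1}$ is large in $\Gamma_{U_1}$ and $\Gamma_U=N\Gamma_{U_1}$. We call $N$ {\it large\/} if it is large in some $\Gamma_U$. An element of $G(\bK)$ is {\it essential\/} if it is non-central and is not infinitely close to the centre at any compact place.

\begin{lm}\label{large}
{\rm1)} The normal closure in $\Gamma_U$ of an essential element contains a large subgroup.

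{\rm2)} The group $[\Gamma_U,\Gamma_U]$ contains a large subgroup, and so does the intersection of two large subgroups.

{\rm3)} The group $[U,U]$ contains an open subgroup.
\end{lm}

\begin{proof}
For 1), apply Lemma~\ref{local} with a standard $k$, and approximate the conjugating elements by elements of $\Gamma_U$. For 2), we may assume that the two subgroups are large in the same $\Gamma_U$. By density they contain elements whose commutator is essential, and 1) applies to this commutator. For 3), apply Lemma~\ref{local} to an essential commutator in $\Gamma_U$.
\end{proof}

Most of the paper is devoted to the following result.

\begin{maintheorem}\label{D}
Let $G$ be as in Theorem~\ref{A}. If $N$ is large in $\Gamma_U$, then $|\Gamma_U/N|\le2w$.
\end{maintheorem}

\section{Orbits on spheres}\label{spheres}

In this section and the next we assume that $n\ge6$ if $F=K$, and $n\ge5$ otherwise. Fix a scalar $\kappa\ne0$ and let $\Sigma$ be the sphere $q=\kappa$. For $x,z\in\Sigma$ put
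$$Y(x,z;\beta,\beta')=\{y\in\Sigma\mid (x,y)=\beta,\ (z,y)=\beta'\}.
$$

A pair $x,z\in\Sigma$ is {\it good\/} if it spans a non-degenerate plane whose orthogonal complement is isotropic at $v_0$. The plane is non-degenerate as soon as $\beta=(x,z)$ satisfies $\beta\bar\beta\ne\kappa^2$. If $v_0$ splits in $F\ne K$, such a pair is always good. Otherwise it is good whenever $|\beta|_{v_0}$ is large, because then the plane is hyperbolic at $v_0$. Since $F$ is discrete in its adele ring, we obtain:

\smallskip
$(*)$ {\it if $\beta=(x,z)$ is confined to a compact subset of $F\otimes\mathbb A'$ and $\beta\bar\beta\ne\kappa^2$, then the pair $x,z$ is good, except for finitely many values of $\beta$.}
\smallskip

The next two lemmas concern ordinary objects. Like $(*)$, they will be applied to internal ones.

\begin{lm}\label{approx}
Let $x,z\in\Sigma$.

{\rm1)} Every rational vector in $\tU x$ lies in $\Gamma_Ux$.

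{\rm2)} If $x,z$ is good, every rational vector in $\tU_xz$ lies in $(\Gamma_U)_xz$.

{\rm3)} Suppose that $x,z$ is good and that the Gram matrix of $x,z,y$ prescribed by $\beta,\beta'$ is non-degenerate. Then the $K$-points of $Y(x,z;\beta,\beta')$ are dense in its $\mathbb A'$-points.
\end{lm}

\begin{proof}
2) Let $y$ be such a vector. By Witt's theorem $y$ is also in the $G_x(K_{v_0})$-orbit of $z$: the determinant and the spinor norm can be corrected in the isotropic space $\langle x,z\rangle^\perp$. The stabiliser $G_{x,z}$ is simply connected, and its simple factors are isotropic at $v_0$. The Hasse principle for it gives $y=gz$ with $g\in G_x(K)$, and strong approximation for it allows us to take $g\in\Gamma_U$. The proof of 1) is the same.

3) The variety is given by $q=c$, $c\ne0$, on $\langle x,z\rangle^\perp$. This is a quadratic space of dimension $\ge4$ over $K$, isotropic at $v_0$. Such affine quadrics satisfy strong approximation outside $v_0$, see \cite{CTX}.
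\end{proof}

Fix a lattice in $V$. Integral vectors are {\it independent modulo $v$} if they form part of a basis of its completion at $v$.

\begin{lm}\label{hensel}
The following holds for almost all $v$. If $x,z\in\Sigma$ are independent modulo $v$ and $\beta,\beta'$ are integral at $v$, then $Y(x,z;\beta,\beta')$ has an $\cO_v$-point $y$ such that both pairs $x,y$ and $z,y$ are independent modulo $v$.
\end{lm}

\begin{proof}
Put $e=[F:K]$. Modulo $v$, the linear equations define an affine space of dimension $e(n-2)$. Since $x$ is anisotropic modulo $v$, the quadratic part of $q$ has rank $\ge e(n-3)\ge3$ on it. So the reduction of $Y$ is a geometrically integral quadric of dimension $e(n-2)-1$. The points dependent on $x$ or on $z$ lie in at most four affine subspaces of the smaller dimension $(e-1)(n-2)$. Over a large residue field there is a smooth rational point outside them, and it lifts.
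\end{proof}

\begin{lm}\label{kneser}
If $N$ is large in $\Gamma_U$, then $\Gamma_U=N\cdot(\Gamma_U)_x$ for every vector $x$ with $q(x)\ne0$.
\end{lm}

\begin{proof}
Take $\kappa=q(x)$. By $(*)$ and the density of $N$, there is $b\in Nx$ such that $x,b$ is good. Put $\beta=(x,b)$. By Zariski density there is $k_0\in(\Gamma_U)_b$ such that $x$, $z_0=k_0x$ and $b$ span a non-degenerate space of dimension $3$. Note that $(z_0,b)=\beta$.

Choose a non-empty hyperfinite set of places $T\supseteq S'$, $v_0\notin T$, so large that at all {\it remaining\/} places $v\notin T\cup\{v_0\}$ the following holds: $F/K$ is unramified, $2\kappa$ is a unit, Lemma~\ref{hensel} applies, the lattice is unimodular, $x$ and $b$ span a unimodular plane in it, and its stabiliser is a direct factor of $U$. Below, ``near'' means near at the places of $T$.

\smallskip
{\it Step 1. Let $h,k\in\Gamma_U$ be sufficiently near $1$ and $k_0$, respectively. Suppose that $hx,kx$ is good, and independent modulo all remaining places. Then $Nhx=Nkx$.}

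Put $Y=Y(hx,kx;\beta,\beta)$. The map $y\mapsto\big((x,y),(z_0,y),q(y)\big)$ is a submersion at $b$. By the implicit function theorem, $Y$ has points near $b$ at the places of $T$. Local orbits are open in the corresponding quadrics, so these points lie in the local components of both $\tU_{hx}hb$ and $\tU_{kx}kb$. At a remaining place $Y$ has integral points by Lemma~\ref{hensel}. All of them lie in both orbits, by Witt's theorem for unimodular lattices.

The Gram matrix prescribed by $Y$ is near that of $x,z_0,b$, so it is non-degenerate. By Lemma~\ref{approx} there is a vector
$$
y\in(\Gamma_U)_{hx}\,hb\ \cap\ (\Gamma_U)_{kx}\,kb .
$$
Since $N$ is normal and $b\in Nx$, the first orbit lies in $Nhx$ and the second in $Nkx$. This proves Step~1.

\smallskip
{\it Step 2.} By density, every coset of $N$ in $\Gamma_U$ contains an element $h$ near $1$ such that $x$ and $x'=hx$ form a good pair, and $x,x',z_0$ are linearly independent. We shall find $k$ such that Step~1 applies to both $1,k$ and $h,k$. Then $Nhx=Nx$, which proves the lemma.

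Let $T'$ be the hyperfinite set of remaining places modulo which $x,x'$ are dependent. For $v\in T$ put $z_v=z_0$. For $v\in T'$ choose $z_v\in\Sigma(\cO_v)$ such that $x,x',z_v$ are linearly independent, and such that $x,z_v$ and $x',z_v$ are independent modulo $v$.

By strong approximation in $F$, choose $\beta_0$ and $\beta_1$ very close to $(x,z_v)$ and $(x',z_v)$ for $v\in T\cup T'$, and integral at the other remaining places. By $(*)$ we may assume that pairs with these inner products are good, and that Lemma~\ref{approx},\,3) applies to $Y'=Y(x,x';\beta_0,\beta_1)$.

Consider the adelic points $z$ of $Y'$ that are near $z_0$, and that at all remaining places are integral and independent of each of $x,x'$. They form an open set, because independence is automatic wherever both $\kappa^2-\beta_i\bar\beta_i$ are units. This set is non-empty, by the implicit function theorem at $T\cup T'$ and by Lemma~\ref{hensel} elsewhere. Hence it contains a rational point $z$. By Lemma~\ref{approx},\,1) we have $z=kx$ with $k\in\Gamma_U$. Strong approximation in $G_x$ allows us to take $k$ near $k_0$.
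\end{proof}

\section{Centrality and reduction of the dimension}\label{central}

Let $N$ be large in $\Gamma_U$, and let
$$
\varphi\colon\Gamma_U\longrightarrow\cA=\Gamma_U/N
$$
be the projection. It remains surjective on every smaller congruence subgroup. Isometries of $V$ act on $G$ by conjugation, and we denote this action by $g\mapsto\theta(g)$.

\begin{lm}\label{invariant}
For every isometry $\theta$ defined over $\bK$ there is a congruence subgroup on which $\varphi\circ\theta=\varphi$. The group $\cA$ is abelian.
\end{lm}

\begin{proof}
The isometries with this property form a group. The isometry group is generated by the maps that fix pointwise a hyperplane $x^\perp$ with $q(x)\ne0$. So we may assume that $\theta$ is such a map. Then $\theta$ acts trivially on $G_x$. By Lemma~\ref{large}, the group $N\cap\theta^{-1}(N)$ contains a subgroup $N_1$ that is large in some $\Gamma_{U_1}$, where we may assume $U_1\le U\cap\theta^{-1}(U)$. The maps $\varphi\circ\theta$ and $\varphi$ agree on $N_1$ and on $(\Gamma_{U_1})_x$. By Lemma~\ref{kneser} they agree on $\Gamma_{U_1}$.

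Taking for $\theta$ the elements of $\Gamma_U$, we see that all inner automorphisms of $\cA$ are trivial.
\end{proof}

\begin{lm}\label{stability}
Let $W\subseteq V$ be a standard non-degenerate subspace, of dimension $\ge5$ if $F=K$ and $\ge4$ otherwise. Assume that the corresponding subgroup $H\le G$ has rank $\ge2$ at $v_0$. Then $N$ contains a large subgroup of $H$, and $\varphi$ maps every congruence subgroup of $H$ lying in $\Gamma_U$ onto $\cA$.
\end{lm}

\begin{proof}
The first claim follows from Lemma~\ref{large},\,2), as $\cA$ is abelian. For the second we use induction on the codimension. Assume it for the group $H_1$ of $W\perp Fx$. Every sufficiently small congruence subgroup $\Delta$ of $H_1$ has a large subgroup lying in $N$. So Lemma~\ref{kneser} gives $\varphi(\Delta\cap H)=\varphi(\Delta)=\cA$.
\end{proof}

\begin{lm}\label{reduction}
It suffices to prove Theorem~\ref{D} for $G=\Spin(V)$, where $\dim V\in\{6,7\}$ and $V$ has Witt index $\ge2$ at $v_0$ and at all finite places.
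\end{lm}

\begin{proof}
By Lemma~\ref{stability}, the theorem for $H$ implies the theorem for $G$. If $F=K$, weak approximation gives a subspace of dimension $7$ and of Witt index $\ge2$ at $v_0$. At finite places the condition is then automatic.

If $F\ne K$, we pass in the same way to dimension $5$. A hermitian space of dimension $5$ represents its determinant, by the Hasse--Minkowski theorem. Hence it contains a subspace $W$ of dimension $4$ and determinant $1$. The group $\SU(W)$ is quasi-split at all finite places. It is also quasi-split at $v_0$: if $v_0$ is real and does not split, the signature of $W$ there is $(2,2)$. Finally, since the determinant is $1$, the isomorphism $\mathsf A_3=\mathsf D_3$ identifies $\SU(W)$ with the spin group of a quadratic space of dimension $6$ over $K$, see \cite[\S\S\,10,\,15]{KMRT}.
\end{proof}

Until the end of the proof of Theorem~\ref{D} we assume that $V$ is as in Lemma~\ref{reduction}.

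\section{$\mathrm K_2$ of the ring of adeles}\label{k2}

\subsection{A central extension}
Let $E$ be the set of pairs $(g,f)$, where $g\in G(\bA)$ and $f\colon gU\cap G(\bK)\to\cA$ satisfies $f(x\gamma)=f(x)\varphi(\gamma)$ for all $\gamma\in\Gamma_U$. By strong approximation the domain of $f$ is a coset of $\Gamma_U$, so $f$ is determined by any one of its values. Put $(g,f)(g',f')=(gg',f'')$, where
$$
f''(xx')=f(x)f'(x')
$$
for all rational $x,x'$ sufficiently close to $g,g'$. Such a function $f''$ exists, by Lemma~\ref{invariant} applied to conjugation by one rational element of $g'U$.

In this way $E$ becomes a central extension of $G(\bA)$ by $\cA$. It has two partial splittings
$$
\rho\colon G(\bK)\to E,\qquad \sigma\colon U\to E .
$$
Here $\rho(g)=(g,f)$ with $f(g)=1$, and $\sigma(u)=(u,\varphi)$. They are related by
\begin{equation}\label{two}
\sigma(\gamma)=\rho(\gamma)\varphi(\gamma),\qquad\gamma\in\Gamma_U .
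\end{equation}
By Lemma~\ref{invariant}, the isometries over $\bK$ act on $E$ by transport of structure. This action is trivial on $\cA$ and commutes with $\rho$.

Let $\theta$ be such an automorphism of $E$, or an inner one. Let $U_1$ be an open subgroup of $U\cap\theta^{-1}(U)$. Then $u\mapsto\theta(\sigma(u))\,\sigma(\theta(u))^{-1}$ is a homomorphism $U_1\to\cA$. Therefore
\begin{equation}\label{cont}
\theta(\sigma(u))=\sigma(\theta(u))\qquad\text{for all }u\in[U_1,U_1].
\end{equation}
Recall from Lemma~\ref{large} that $[U_1,U_1]$ contains an open subgroup.

\subsection{Steinberg groups}
Let $R$ be a commutative $\mathbb Q$-algebra. For a long root $\alpha$ and $a,b\in R^*$, consider in the Steinberg group $\St(\Phi,R)$ the usual elements $x_{\pm\alpha}(r)$, $h(a)=h_\alpha(a)$, and the symbols
$$
\{a,b\}=h(ab)h(a)^{-1}h(b)^{-1}.
$$
The groups $\St(\mathsf A_1,R)$ and $\St(\mathsf C_2,R)$ are perfect, and the latter has no non-split central extensions \cite[\S\,5]{St71}. The symbols are central. By \cite[\S\,1]{St73} they satisfy $\{a,1\}=1$, $\{a,b\}=\{b^{-1},a\}$, and
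\begin{equation}\label{rel}
\begin{gathered}
\{a,b\}\{ab,z\}=\{a,bz\}\{b,z\},\qquad \{a,bz^2\}=\{a,b\}\{a,z^2\},\\
\{a,b\}=\{a,-ab\},\qquad \{a,b\}=\{a,(1-a)b\}\quad\text{if }1-a\in R^*.
\end{gathered}
\end{equation}
Let $d_a$ be the automorphism $x_{\pm\alpha}(r)\mapsto x_{\pm\alpha}(a^{\pm1}r)$ of $\St(\mathsf A_1,R)$. Conjugation by $h(a)$ equals $d_{a^2}$, and
\begin{equation}\label{diag}
d_a(h(b))=\{a,b\}h(b).
\end{equation}

\begin{lm}\label{clean}
Suppose that every element of $R$ is the sum of a unit and an idempotent. Then $\St(\mathsf C_2,R)\to\Sp(4,R)$ is surjective, and its kernel is generated by the symbols.
\end{lm}

\begin{proof}
For local rings this is Stein's theorem \cite[Theorem~2.13]{St73}. The functor $\St(\mathsf C_2,-)$ commutes with filtered colimits. On $\mathbb Q$-algebras it also commutes with finite products. Indeed, each root element is a product of elements of the other root subgroups over the same factor, so the commutator formula shows that root elements over different factors commute.

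Our assumption implies that the stalks of $R$ over the spectrum of its Boolean algebra of idempotents are local. So, for a given element, each claim holds on a neighbourhood of every point of this spectrum. By compactness it holds on all factors of some finite decomposition of $R$.
\end{proof}

The assumption holds for $\mathbb A$, as one checks at each place. Hence it holds for $\bA$ and its direct factors.

\begin{lm}\label{deodhar}
Let $G$ be quasi-split over a field $k\supseteq K$. If a central extension of $G(k)$ splits over a long root subgroup $\SL(2,k)$, then it splits.
\end{lm}

\begin{proof}
For split groups see \cite{Mat}. The quasi-split case, which is needed only for unitary groups, is due to Deodhar \cite{Deo}. We recall its last step. Here $\dim V=6$, and the kernel of the universal central extension is generated by the symbols of the long root group $\SL(2,k)$ and of the short root group $\SL(2,k')$, where $[k':k]=2$. Factor out the former. Computing the commutator of the two coroots in two ways by \eqref{diag}, we find that the short symbols $\{a,t\}$ with $a\in k^*$ vanish. By \eqref{rel}, a short symbol $\{s,t\}$ then depends only on $s,t$ modulo $k^*$. For $s,t\notin k$ we may rescale so that $s+t\in\{0,1\}$, and then $\{s,t\}=1$.
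\end{proof}

\subsection{The symbol}
For a set $T$ of places outside $S$, let $\bA_T$ be the corresponding direct factor of $\bA$. We regard $\bA_T^*$ as a subgroup of $\bA^*$. A {\it frame\/} over $\bA_T$ is a pair of mutually orthogonal hyperbolic pairs $e_1,f_1$ and $e_2,f_2$ in $V\otimes\bA_T$. It determines a long root subgroup $\SL(2,\bA_T)\le G(\bA)$, whose element $h(t)$ multiplies $e_1,e_2$ by $t$ and $f_1,f_2$ by $t^{-1}$. The isometry $e_1\mapsto ae_1$, $f_1\mapsto a^{-1}f_1$ acts on this subgroup as $d_a$.

By our assumption on the Witt index there is a frame over $\bA$. Fix one. It lies in a split subspace of dimension $5$, whose spin group is $\Sp(4,\bA)$. The resulting map $\St(\mathsf C_2,\bA)\to G(\bA)$ lifts uniquely to $E$. Let
$$
c(a,b)\in\cA,\qquad a,b\in\bA^*,
$$
be the image of $\{a,b\}$, and let $\cA_0\le\cA$ be generated by these elements. Write $c_T(a,b)$ for the symbol of the $T$-components of $a$ and $b$. Since $\St(\mathsf C_2,-)$ commutes with products, $c$ is the product of the $c_T$ over any partition of the places into a standard finite number of internal sets.

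\begin{lm}\label{symbol}
{\rm1)} The symbol $c$ is bimultiplicative and skew-symmetric.

{\rm2)} For any frame over $\bA_T$, the map $\St(\mathsf A_1,\bA_T)\to G(\bA)$ lifts uniquely to $E$, and the lift takes $\{a,b\}$ to $c(a,b)$.

{\rm3)} For every $a$ and every hyperfinite $T$, the map $c(a,-)$ is trivial on an open subgroup of $\bA_T^*$.

{\rm4)} There are a hyperfinite set $T_0$ and a compact open subgroup $O_0\le\bA_{T_0}^*$ such that $c(O,O)=1$, where $O=O_0\times\prod_{v\notin S\cup T_0}\cO_v^*$.
\end{lm}

\begin{proof}
1) Put $\delta(a,b,z)=c(a,bz)c(a,b)^{-1}c(a,z)^{-1}$. By \eqref{rel} this equals $c(ab,z)c(a,z)^{-1}c(b,z)^{-1}$, so $\delta$ is symmetric in all three variables. The set $P_a=\{z\mid\delta(a,-,z)=1\}$ is a subgroup, and $\delta(a,b,z)$ depends only on $b$ and $z$ modulo $P_a$. By \eqref{rel}, $P_a$ contains the squares, and it contains $1-a$ if this is a unit. By symmetry, $P_{au^2}=P_a$. So $P_a$ contains all ideles of the form $y^2(1-au^2)$ with $y,u\in\bA^*$. Every idele $z$ whose quadratic Hilbert symbols $(a,z)_v$ are all trivial has this form, since the corresponding conic has a point with non-zero coordinates at each place, and with unit coordinates at almost all places.

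Given $a,b,z$, we choose ideles $b',z'$ such that
$$
(a,b')_v=(a,b)_v,\qquad (a,z')_v=(a,z)_v,\qquad (b',z')_v=1\qquad\text{for all }v.
$$
If $(a,b)_v=1$, replace $b_v$ by $1$. Otherwise, if $(a,z)_v=1$, replace $z_v$ by $1$. The other places form a hyperfinite set. At each of them there are at least four square classes, so we can take $b'_v$ outside the class of $a_v$. Then the characters $(a,-)_v$ and $(b',-)_v$ are independent, and $z'_v$ exists. Now $\delta(a,b,z)=\delta(a,b',z')=\delta(b',a,z')=1$. Skew-symmetry follows from $c(a,b)=c(b^{-1},a)$.

2) By Witt's theorem the frame is conjugate under $G(\bA)$ to the fixed one, after rescaling $e_1,f_1$ to correct the spinor norm. By 1) and \eqref{diag}, the automorphisms $d_a$ do not change the images of the symbols.

3) By \eqref{diag} and 1), $c(a,b^2)$ is the commutator in $E$ of lifts of $h(a)$ and $h(b)$. By \eqref{cont} it is trivial for $b$ in an open subgroup. The squares of an open subgroup of $\bA_T^*$ form an open subgroup.

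4) Choose $T_0$ such that outside it $6$ is a unit and $U$ contains the group $\prod\SL(2,\cO_v)$ of the fixed frame. For integral $r$ supported outside $T_0$, the image of $x_{\pm\alpha}(r)$ in $E$ is a commutator of lifts of two elements of this group, namely $h(2^{\pm1})$ and $x_{\pm\alpha}(r/3)$. Hence it lies in $\sigma(U)$. So the symbols of units supported outside $T_0$ lie in $\sigma(U)\cap\cA=1$. Next, $c(a,b^2)=1$ whenever $h(a),h(b)\in U$. Thus we may take for $O_0$ the squares of a small compact open subgroup of $\bA^*_{T_0}$.
\end{proof}

\section{Reciprocity: finiteness of the group of symbols}\label{rec}

Let $L/\bK$ be a quadratic extension and $L^1$ its group of elements of norm $1$. At every place $v\notin S$ that splits in $L$ we choose, internally, one of the two embeddings $L\to K_v$. An element of $L^1$ then defines an idele, whose components at the non-split places are set equal to $1$. We denote this idele by the same letter.

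\subsection{The reciprocity law}

\begin{lm}\label{reciprocity}
For every hyperfinite set $T$ of places outside $S$ there is a quadratic extension $L$, split at $T$ and at $v_0$, with the following property. There is an open subgroup of the compact group $\prod L_v^1$, where $v$ runs over the non-split places outside $S$, such that
$$
c(s,t)=1
$$
for all $s\in L^1$ and all $t\in L^1$ lying in this subgroup.
\end{lm}

We call such elements $t$ {\it admissible}.

\begin{proof}
By weak approximation there is a subspace of dimension $5$ that is split at $T$ and $v_0$. It represents its determinant, by the Hasse--Minkowski theorem. So it contains a subspace $Q$ of dimension $4$ and square determinant, which is hyperbolic at $T$ and $v_0$. Up to a scalar, $Q$ is a quaternion algebra $D$ with its norm form, and $D$ splits at these places. By weak approximation $D$ has a quadratic subfield $L$ split at them. Write $Q=L\perp Lj$.

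Left multiplication embeds $L^1\subset\SL(1,D)$ in $G$. Let $y_t\in G(\bK)$ be the image of $t$. For $s\in L^1$, let $\theta_s$ be the isometry that multiplies $L$ by $s$ and is trivial on $L^\perp$. It centralises the torus $L^1$. Hence
$$
\theta_s(\rho(y_t))=\rho(y_t).
$$

Write $y_t=y'y''$, where $y'$ is supported on the split places and $y''$ on the non-split ones. Over the split places, the planes $L$ and $Lj$ give a frame in which $y'=h(t)$ and $\theta_s$ acts as $d_s$. By Lemma~\ref{symbol},\,2) and \eqref{diag}, $\theta_s$ multiplies any lift of $y'$ by $c(s,t)$.

Over the non-split places all the $\theta_s$ lie in one compact group. So there they all normalise one open subgroup of $U$. The argument for \eqref{cont} now gives an open subgroup, {\it independent of $s$}, on which $\theta_s$ commutes with $\sigma$. If $y''$ lies in it, then $\theta_s$ fixes $\sigma(y'')$. As $\rho(y_t)$ is the product of a lift of $y'$ and $\sigma(y'')$, we get $c(s,t)=1$.
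\end{proof}

\subsection{Auxiliary primes}
The image of the cyclotomic character of $K$ is an open subgroup of $\widehat{\mathbb Z}^*$. Fix a multiple $w$ of $6$ such that the group of squares of this image contains
$$
\prod_{\ell\mid w}(1+w\mathbb Z_\ell)\times\prod_{\ell\nmid w}(\mathbb Z_\ell^*)^2 .
$$
Call a prime $\fp\notin S\cup T_0$ {\it plain\/} if $K_\fp=\mathbb Q_p$ with $p$ odd. Then $\cO_\fp^*$ is topologically cyclic, and its topological generators form an open set.

\begin{lm}\label{primes}
Let $L$ be a quadratic extension, $m\ge1$ an integer, and $T$ a hyperfinite set of places outside $S$. Let $\Omega$ be a non-empty open subset of $\prod_{v\in T}L_v^1$. Then there are arbitrarily large plain primes $\fq$, split in $L$, with the following properties:
\begin{enumerate}
\item[{\rm1)}] $\gcd(\mathrm N\fq-1,m)$ divides $w$;
\item[{\rm2)}] some $t\in L^1\cap\Omega$ has valuation $\pm1$ at $\fq$ and is a unit outside $S\cup T\cup\{\fq\}$.
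\end{enumerate}
\end{lm}

\begin{proof}
It suffices to treat ordinary data. By Hilbert's Theorem 90, $\Omega$ contains $\tau/\bar\tau$ for an idele $\tau$ of $L$ supported on $T$. Let $k$ be any idele of $K$. By the Chebotarev theorem there are infinitely many primes of $L$, of degree one over $\mathbb Q$, whose uniformising idele $\pi$ satisfies
$$
\pi k\tau u=\lambda\in L^*,
$$
with $u$ in a prescribed small open subgroup of the ideles. Let $\fq$ lie below such a prime. The factor $k$ cancels in $t=\lambda/\bar\lambda$, so 2) holds.

If the open subgroup is small enough, $\mathrm N\fq$ modulo $m$ is the value of the cyclotomic character of $L$ on $k\tau$, suitably normalised. On ideles of $K$ this character is the square of the cyclotomic character of $K$. Thus, by varying $k$, we can make $\mathrm N\fq$ congruent modulo $m$ to any element $z$ of a certain coset of the group displayed above. Such a coset contains $z$ with $v_\ell(z-1)\le v_\ell(w)$ for all $\ell$. For $\ell\nmid w$ this holds because $\ell\ge5$, so that there are at least two non-zero squares modulo $\ell$. This gives 1).
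\end{proof}

We call $\fq$ the {\it extra prime\/} of $t$. Admissibility is an open condition at a hyperfinite set of non-split places. So it can always be imposed in addition to conditions at split places.

\subsection{Symbols at one prime}
For a plain prime $\fp$ with uniformiser $\pi$ put
$$
C_\fp=c_\fp(\pi,\cO_\fp^*).
$$
By Lemma~\ref{symbol},\,4) this subgroup of $\cA$ does not depend on $\pi$.

\begin{lm}\label{exponent}
The group $C_\fp$ is cyclic of order dividing $w$.
\end{lm}

\begin{proof}
The quotient of $\cO_\fp^*$ by its $w$-th powers is cyclic of order dividing $w$. So we have to show that $c_\fp(\pi,u^w)=1$ for $u\in\cO_\fp^*$.

Take $L$ from Lemma~\ref{reciprocity}, split at $T_0\cup\{\fp\}$. We construct four elements $s,t,g,\eta$ of $L^1$. In each application of the reciprocity law, the places where both arguments lie in $O$ contribute nothing.

\smallskip
$\bullet$ Choose $s$ of valuation $1$ at $\fp$. We may assume that $\pi$ is its component at $\fp$. By Lemma~\ref{symbol},\,3), the map $c_\fp(s,-)$ is trivial on an open subgroup of $\cO_\fp^*$. Let $m$ be the index of this subgroup. Let $T$ consist of $T_0$ and the places other than $\fp$ where $s$ is not a unit.

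\smallskip
$\bullet$ By Lemma~\ref{primes}, choose an admissible $t$ that topologically generates $\cO_\fp^*$ and is very close to $1$ on $T$. Let $\fq$ be its extra prime. By Lemma~\ref{symbol},\,3) we may assume that the $T$-component of $t$ lies in an open subgroup of $O\cap\bA_T^*$ on which $c(s,-)$ is trivial. Reciprocity for $s$ and $t^d$ gives
\begin{equation}\label{r1}
c_\fp(s,t^d)\,c_\fq(s,t^d)=1\qquad\text{for all }d.
\end{equation}

$\bullet$ By Lemma~\ref{primes} again, choose $g$ that topologically generates $\cO_\fq^*$ and lies in $O_0$ on $T_0$. We require its extra prime $\fr$ to lie outside $T\cup\{\fp,\fq\}$, and its norm $r=\mathrm N\fr$ to satisfy $r>m$ and $\gcd(r-1,m)\mid w$. Away from $\fq$ and $\fr$, both $g$ and $t$ lie in $O$. Hence
\begin{equation}\label{r2}
c_\fq(g^e,t^d)\,c_\fr(g^e,t^d)=1\qquad\text{for all }d,e.
\end{equation}

$\bullet$ Since $v_0$ splits in $L$, Dirichlet's unit theorem gives an $S$-unit $\eta\in L^1$ that is not a root of unity. Replacing it by a power, we may assume that it is admissible and lies in $O$. Hence
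\begin{equation}\label{r3}
c_\fr(g^e,\eta^k)=1\qquad\text{for all }e,k.
\end{equation}

We now choose the internal exponents $d$, $e$ and $k$, in this order. The closure of the powers of $\eta$ in $\cO_\fr^*=\mathbb Z_r^*$ is an open subgroup. Its index $m'$ divides $(r-1)r^i$ for some $i$, so $\gcd(m,m')$ divides $w$. Since $t$ generates $\cO_\fp^*$ topologically, there is $d_0$ such that $c_\fp(s,t^d)=c_\fp(s,u^w)$ whenever $d\equiv wd_0\pmod m$. By the Chinese remainder theorem we can choose $d$ with
$$
d\equiv wd_0\pmod m,\qquad d\equiv0\pmod{m'}.
$$

Next, $s$ is a unit at $\fq$, so the powers of $g$ approximate it there. By Lemma~\ref{symbol},\,3) there is $e$ with
$$
c_\fq(g^e,t^d)=c_\fq(s,t^d).
$$
Finally, as $m'\mid d$, the powers of $\eta$ approximate $t^d$ at $\fr$. So there is $k$ with
$$
c_\fr(g^e,\eta^k)=c_\fr(g^e,t^d).
$$
Combining \eqref{r1}, \eqref{r2} and \eqref{r3}, we obtain
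$$
c_\fp(\pi,u^w)=c_\fq(s,t^d)^{-1}=c_\fq(g^e,t^d)^{-1}=c_\fr(g^e,t^d)=c_\fr(g^e,\eta^k)=1 .\qedhere
$$
\end{proof}

\begin{lm}\label{finite}
The group $\cA_0$ is cyclic of order dividing $w$.
\end{lm}

\begin{proof}
We claim that for any ideles $a_1,a_2,b$ there is a plain prime $\fq$ with $c(a_1,b),c(a_2,b)\in C_\fq$.

Take a hyperfinite $T\supseteq T_0$ outside which the three ideles are units, so that $c(a_i,b)=c_T(a_i,b)$. Take $L$ from Lemma~\ref{reciprocity}, split at $T$. By weak approximation and Lemma~\ref{symbol},\,3) there are $s_i\in L^1$ with $c_T(s_i,b)=c_T(a_i,b)$. Let $T'$ be the set of places outside $T$ where $s_1$ or $s_2$ is not a unit. By Lemma~\ref{primes}, choose an admissible $t$ very close to $b$ on $T$ and to $1$ on $T'$, with extra prime $\fq$. Then
$$
1=c(s_i,t)=c_T(a_i,b)\,c_\fq(s_i,t).
$$
The last factor lies in $C_\fq$, which proves the claim.

In particular, the groups $C_\fq$ generate $\cA_0$. Given distinct plain primes $\fp_1,\fp_2$, let $a_i$ be a uniformiser at $\fp_i$. Choose $b$, supported on $\fp_1$ and $\fp_2$, such that $c(a_i,b)$ generates $C_{\fp_i}$. The claim shows that $C_{\fp_1}$ and $C_{\fp_2}$ lie in a common $C_\fq$. Thus $\cA_0$ is a directed union of cyclic groups of order dividing $w$.
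\end{proof}

\section{Finite width: proofs of Theorems A--D}\label{proofs}

By weak approximation, fix a standard subspace $W\subset V$ of dimension $5$ such that:

\smallskip
$\bullet$ $W$ is split at $v_0$, and at the finitely many finite places where $G$ is not quasi-split;

$\bullet$ at each real place, $W$ is either split or definite.
\smallskip

Such subspaces exist locally, by the conditions of Lemma~\ref{reduction}. Put $H=\Spin(W)$, and let $\mathrm O(W)$ be the orthogonal group of $W$ over $\bK$.

\begin{lm}\label{rational}
Let $\psi$ be an $\mathrm O(W)$-invariant homomorphism from $H(\bK)$ to an abelian group. Then its image has order at most $2$.
\end{lm}

\begin{proof}
Let $M\le\mathrm O(W)$ be the image of $\ker\psi$. It is a normal subgroup. It suffices to show that $M$ contains the image of $H(\bK)$.

If $q(a)\ne0$, then $a^\perp\cap W$ is isotropic at every real place where $W$ is. Hence these two spaces have the same spinor norms, and $H(\bK)$ is transitive on the vectors of length $q(a)$. If $b=ua$ with $u\in H(\bK)$, then the product of reflections $\tau_b\tau_a$ is the image of $u\,\tau_a(u)^{-1}\in\ker\psi$. Thus the class of $\tau_a$ modulo $M$ depends only on $q(a)$.

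A non-trivial element of the image of $H(\bK)$ is a product of two or four reflections $\tau_{a_i}$. We claim that some non-degenerate subspace $Z$ of dimension $3$ represents all the $q(a_i)$. Take any non-degenerate plane. It represents these values locally outside a hyperfinite set of places. By weak approximation, extend it to a space $Z$ that is isotropic at those places of this set where $W$ is isotropic. The other places of the set are real, and $W$ is definite there. So the Hasse--Minkowski theorem proves the claim.

Therefore our element is congruent modulo $M$ to a rotation of $Z$ with trivial spinor norm. Such a rotation has the form $\tau_a\tau_b$ with $q(a)=q(b)$, so it lies in $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
We first show that $E/\cA_0$ splits over $H(\bA)$. Let $T_1$ be the standard finite set of places outside $S$ where $W$ is not split. Write $\bA=\mathbf B\times\prod_{v\in T_1}\bK_v$, where the field $\bK_v$ is the ultrapower of $K_v$.

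We have $H(\mathbf B)=\Sp(4,\mathbf B)$, and the extension splits over this group by Lemmas~\ref{clean} and~\ref{symbol},\,2). For $v\in T_1$ the group $G$ is quasi-split over $\bK_v$. The extension splits over the long root subgroup $\SL(2,\bK_v)$, because the symbols have been factored out. By Lemma~\ref{deodhar} it splits over $G(\bK_v)$, and hence over $H(\bK_v)$. The groups $H(\mathbf B)$ and $H(\bK_v)$ are perfect, the latter because $W$ is isotropic at $v$. So the images of these splittings commute, and we get a splitting $\lambda$ over $H(\bA)$. It is unique, and therefore $\mathrm O(W)$-equivariant.

On $H(\bK)$, the splittings $\lambda$ and $\rho$ differ by an $\mathrm O(W)$-invariant homomorphism to $\cA/\cA_0$. By Lemma~\ref{rational} its image has order at most $2$. On $U\cap H(\bA)$, the splittings $\lambda$ and $\sigma$ differ by a homomorphism that is trivial on an open subgroup, by Lemma~\ref{large},\,3). So by \eqref{two} there is a congruence subgroup of $H$ on which $\varphi$ takes at most two values modulo $\cA_0$. By Lemma~\ref{stability}, $\varphi$ maps this subgroup onto $\cA$. Lemma~\ref{finite} now gives $|\cA|\le2w$.
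\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Suppose that for some $\varepsilon$ there is a counterexample $(\Delta_k,\gamma_k)$ for every $k$. This sequence defines an internal congruence subgroup $\Delta$ and an essential element $\gamma\in\Delta$. The normal closure $N$ of $\gamma$ is the union of the internal sets $B_k=B_k(\gamma,\Delta)$ over all standard $k$. By Lemma~\ref{large},\,1) and Theorem~\ref{D}, the group $N\cap\Gamma_U$ has index at most $2w$ in some $\Gamma_U\le\Delta$.

Choose coset representatives $x_1=1,x_2,\dots,x_r$. By saturation, $\Gamma_U=\bigcup_ix_i(B_k\cap\Gamma_U)$ for some standard $k$. Then $N\cap\Gamma_U=B_k\cap\Gamma_U$. So $B_k$ contains an internal subgroup of index at most $2w$ in $\Gamma_U$. By \L o\'s's theorem this contradicts the choice of the sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $\gamma\in\Gamma$ be non-central. By Margulis's normal subgroup theorem \cite{Mar}, its normal closure contains a normal subgroup $\Gamma_0$ of finite index in some congruence subgroup $\Delta$. Take a non-central $\gamma_0\in\Gamma_0$. Its $\Delta$-conjugacy class is a finite union of $\Gamma_0$-classes, so it lies in some $B_j(\gamma,\Gamma)$. By Theorem~\ref{B} applied to $\gamma_0$, some $B_k(\gamma,\Gamma)$ contains a subgroup of finite index in $\Gamma$.

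This gives 1), since the centre is finite. It gives 3), since a bi-invariant metric is bounded on $B_k(\gamma,\Gamma)$. Finally, $\Gamma$ contains a non-abelian free group, so every non-trivial word has a non-central value. The set of values is invariant under conjugation, and 2) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Every simply connected group of type $\mathsf B_l$ over a number field is a spin group. By the arithmeticity theorem \cite{Mar}, a lattice in $\SO(p,q)$ with $p+q$ odd therefore contains, with finite index, the image of a group covered by Theorem~\ref{A}. The normal closure of any non-trivial element of the lattice has finite index, so the preceding proof applies.

For the second statement, choose $K$, $F$ and $V$ so that $G(K_{v_0})$ is the given group, up to isogeny. Require that there is at least one archimedean place other than $v_0$, and that all such places are compact. Let $S$ consist of $v_0$ and the archimedean places. Then $G$ is anisotropic over $K$, and its $S$-arithmetic subgroups are cocompact lattices in $G(K_{v_0})$.
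\end{proof}

\section{Concluding remarks}\label{final}

$\bullet$ Our results do not cover all lattices of higher rank. We have not treated forms over non-commutative division algebras, exceptional groups, forms in fewer variables, or groups whose rank is at most $1$ at each place of $S$. Theorem~\ref{B} implies finiteness of the congruence kernel, so any extension of it has to include a solution of the congruence subgroup problem. On the other hand, Lemma~\ref{exponent} uses only one-dimensional tori and should apply much more widely.

\begin{prob}
Extend Theorem~\ref{B} to all $S$-arithmetic groups of higher rank whose congruence kernel is known to be central.
\end{prob}

$\bullet$ Since we use ultrapowers, we obtain no numerical bounds. However, the proof involves only a bounded number of applications of the reciprocity law, and class numbers play no role in it. For Chevalley groups the elementary width is bounded independently of the ground field \cite{KLPV}, which suggests the following question.

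\begin{prob}
Can the constant $k$ in Theorem~\ref{B} be bounded explicitly in terms of $\dim V$ and $\varepsilon$ alone?
\end{prob}

\end{document}
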